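\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\<{\langle}
\def\>{\rangle}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\S{\mathbb{S}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cX{\mathcal{X}}
\def\bE{\mathbf{E}}
\def\bP{\mathbf{P}}
\def\d{\mathrm{d}}
\def\e{\mathrm{e}}
\def\div{\mathrm{div}\,}

\begin{document}

\title{Global regular solutions of the Boltzmann equation with large data and arbitrarily weak transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Boltzmann equation on $\T^3$ with cutoff kernel $|v-v_*|^\gamma b$, $0\le\gamma<1$, we prove that an arbitrarily weak transport noise gives unique global regular solutions for large data, with high probability. The noise preserves mass, momentum, energy and entropy. For hard spheres, we obtain regularity on any given time interval when the noise is strong.
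\end{abstract}

\section{Introduction}

Whether large regular data for the spatially inhomogeneous Boltzmann equation give global regular solutions is a central open problem of kinetic theory, see \cite{Vil}. DiPerna and Lions \cite{DL} constructed global renormalized solutions for large data. In three dimensions, global regular solutions are known under a smallness condition: near equilibrium \cite{Ukai}, near vacuum \cite{IS}, near homogeneous solutions \cite{AEP,GMM}, or for large amplitudes with small relative entropy and a further integral smallness condition \cite{DHWY}. Without angular cutoff, regularity holds conditionally on bounds for the hydrodynamic fields \cite{ImS}.

For the 3D Navier--Stokes equations, the corresponding problem has a positive answer in the presence of noise. Galeati \cite{Gal} observed that a transport noise with short correlation length acts as a diffusion. Flandoli and Luo \cite{FL} used this to suppress blow-up in the vorticity equation with high probability, and Agresti \cite{Agr} recently treated the velocity equation. These results require a noise of large intensity. Less is known for kinetic equations. Regularization by noise has been proved for linear equations \cite{FFPV} and for point charges on the line \cite{DFV}. For the Boltzmann equation, the closest work is that of Punshon-Smith and Smith \cite{PSS}, who constructed renormalized martingale solutions with a transport noise acting on the velocities. To our knowledge, no transport noise has been shown to give global regularity or uniqueness for large data.

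The purpose of this paper is to provide such a noise, and to show that it can be arbitrarily weak. It acts on the positions and depends on the velocities, like the noises in the kinetic formulation of stochastic conservation laws \cite{GS}. Our starting point is the method of Luo, Xie and Zhao \cite{LXZ}, which extends \cite{FGL} to homogeneous noises on the full space. One writes the equation in mild form with respect to the It\^o corrector. The stochastic convolution is then bounded by a Lebesgue norm of the Fourier transform of the covariance, times a norm of the solution which the noise preserves. Here the full space is the space of velocities. Since the corrector is small, we also need a nonperturbative estimate for the Boltzmann equation with spatial diffusion; this is the main new ingredient.

We first fix the notation, then describe the noise and state the results. Let $\T^3=\R^3/\Z^3$ and $\<v\>=(1+|v|^2)^{1/2}$, and let $\|\cdot\|_p$ be the norm of $L^p(\T^3)$. For a function $f$ on $\T^3\times\R^3$ we put
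$$[f]_k=\sup_{x,v}\<v\>^k|f(x,v)|,\qquad m_j[f](x)=\int_{\R^3}\<v\>^j|f(x,v)|\,\d v .$$
For a solution $f$ we write $m_j(t)=m_j[f_t]$, and we call $m_2$ the energy density. The set $\cX_k$ consists of the continuous functions $f\ge0$, Lipschitz in $x$, such that
$$\|f\|_{\cX_k}:=[f]_{k+1}+[\nabla_xf]_k<\infty .$$
The notation $X\lesssim Y$ means $X\le CY$, with a constant whose dependence is specified in each section.

\subsection{Structure of the noise}

Let $W=W(t,v)$ be a centered Gaussian field with values in $\R^3$, Brownian in time with respect to a given filtration, such that
$$\bE[W(t,v)\otimes W(s,v')]=(t\wedge s)\,Q(v-v').$$

\begin{assumption}\label{ass}
The covariance $Q$ is integrable and of class $C^2$, and $Q(0)=2\kappa I_3$ for some $\kappa>0$.
\end{assumption}

We take a version of $W$ which is continuous in $(t,v)$. An orthonormal basis $\{\sigma_i\}$ of the Cameron--Martin space gives
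$$W(t,v)=\sum_i\sigma_i(v)B^i_t,\qquad \sum_i\sigma_i(v)\otimes\sigma_i(v')=Q(v-v'),$$
with independent Brownian motions $B^i$. Let $\widehat Q(\xi)=\int \e^{-\mathrm i\xi\cdot v}Q(v)\,\d v$, and let $\|\widehat Q\|_\infty$ be the supremum of its operator norm. By Plancherel's identity, for $g\in L^1\cap L^2(\R^3;\R^3)$,
\begin{equation}\label{cov}
\sum_i\Big|\int g\cdot\sigma_i\,\d v\Big|^2=\iint g(v)\cdot Q(v-v')g(v')\,\d v\,\d v'\le\|\widehat Q\|_\infty\|g\|_{L^2(\R^3)}^2 .
\end{equation}

\begin{example}\label{ex}
Let $Q_{\kappa,\ell}(v)=2\kappa\,\e^{-|v|^2/2\ell^2}I_3$. The noise is smooth in $v$, its intensity $\kappa$ does not depend on $\ell$, and $\|\widehat Q_{\kappa,\ell}\|_\infty=2(2\pi)^{3/2}\kappa\ell^3$ vanishes as $\ell\to0$.
\end{example}

\subsection{Stochastic Boltzmann equation}

We consider on $\T^3\times\R^3$ the equation
\begin{equation}\label{SBE}
\d f+v\cdot\nabla_xf\,\d t+\circ\,\d W(t,v)\cdot\nabla_xf=\cC(f)\,\d t,\qquad f|_{t=0}=f_0 .
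\end{equation}
The collision operator is $\cC(f)=\cC^+(f,f)-fLf$, where
$$\cC^+(f,h)(v)=\int_{\R^3}\int_{\S^2}|v-v_*|^\gamma\, b\Big(\frac{v-v_*}{|v-v_*|}\cdot\sigma\Big)f(v')h(v'_*)\,\d\sigma\,\d v_*,$$
$$Lf(v)=\int_{\R^3}|v-v_*|^\gamma f(v_*)\,\d v_*,\qquad v',\,v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .$$
Here $0\le\gamma\le1$ and $b\ge0$ is bounded. Without loss of generality, $b$ is even and has integral one over $\S^2$; then $\cC^+$ is symmetric. The range $\gamma<1$ contains the cutoff versions of Maxwell molecules and of all hard inverse power potentials. Hard spheres correspond to $\gamma=1$.

Put $\Phi_t(v)=tv+W(t,v)$. A \emph{solution} on $[0,\tau)$ is an adapted function $f\ge0$, continuous in $(t,x,v)$, with $[f_t]_{k+1}$ locally bounded in time, such that for all $(t,x,v)$
\begin{equation}\label{char}
f_t(x+\Phi_t(v),v)=f_0(x,v)+\int_0^t\cC(f_s)(x+\Phi_s(v),v)\,\d s .
\end{equation}
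The noise only translates each function $f(\cdot,v)$. It therefore preserves mass, momentum, energy, entropy and all $L^p$ norms, and global Maxwellians remain stationary. Nevertheless, the It\^o form of \eqref{SBE} is
\begin{equation}\label{ito}
\d f+v\cdot\nabla_xf\,\d t+\sum_i\sigma_i(v)\cdot\nabla_xf\,\d B^i_t=\big(\kappa\Delta_xf+\cC(f)\big)\,\d t .
\end{equation}
For large $k$ and $f_0\in\cX_k$, there is a unique maximal solution (Proposition \ref{local}); we denote its lifetime by $\tau$. Our first result is the following.

\begin{theorem}\label{main}
There is an exponent $k=k(\gamma,b)$ with the following properties.
\begin{itemize}
\item[\rm(1)] Let $0\le\gamma<1$. For any $\kappa,R,T>0$ there are $A,K,C,c>0$, depending only on $\gamma,b,\kappa,R,T$, such that
$$\bP\Big(\tau>T,\ \ \sup_{t\le T}\|m_2(t)\|_\infty<A,\ \ \sup_{t\le T}\|f_t\|_{\cX_k}\le K\Big)\ge1-C\exp\Big(-\frac{c}{\|\widehat Q\|_\infty}\Big)$$
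for every $Q$ satisfying Assumption \ref{ass} with this $\kappa$, and every $f_0\in\cX_k$ with $\|f_0\|_{\cX_k}\le R$.
\item[\rm(2)] If $\gamma=1$, the same holds for all $\kappa\ge\kappa_0(b,R,T)$.
\end{itemize}
\end{theorem}

For the noise of Example \ref{ex}, the probability of blow-up before time $T$ is thus at most $C\exp(-c\ell^{-3})$. In (1), the intensity $\kappa$ and the size $R$ of the data are unrelated. No lower bound on the density is assumed. Data which are smooth in $x$ remain so, see Remark \ref{smooth}.

To reach infinite times, we update the parameters of the noise at times $0=t_0<t_1<\dots$ On $[t_n,t_{n+1}]$, the increments of $W$ are those of a noise with covariance $Q_{\kappa_n,\ell_n}$, started afresh at $t_n$. Formula \eqref{char} still defines the solutions.

\begin{theorem}\label{global}
Let $0\le\gamma<1$ and $\varepsilon>0$, and put $\kappa_n=\varepsilon2^{-n-1}$ for $n\ge0$.
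\begin{itemize}
\item[\rm(1)] Take $t_n=n$. For every $R>0$ there is a deterministic sequence $\ell_n>0$ such that $\bP(\tau=\infty)\ge1-\varepsilon$ for all $f_0\in\cX_k$ with $\|f_0\|_{\cX_k}\le R$.
\item[\rm(2)] There is a feedback rule, depending only on $\gamma,b,\varepsilon$, which selects stopping times $t_{n+1}\le t_n+1$ and selects $\ell_n$ as a function of $n$ and $\|f_{t_n}\|_{\cX_k}$, such that for every $f_0\in\cX_k$, almost surely, $t_n\to\infty$ and $\tau=\infty$.
\end{itemize}
In both cases, each component of $W(\cdot,v)$ has quadratic variation at most $2\varepsilon$ over the whole half-line.
\end{theorem}

We do not obtain infinite lifetime for a noise with time-independent covariance, nor do we treat hard spheres with a weak noise.

The strategy is to bound the energy density, which controls all the other norms. Suppose that $m_2\le A$, and let $V$ be the speed measured by a high moment of $f$. A particle is accelerated by the energy it meets along its path. Because of the term $\kappa\Delta_x$, the time integral of $m_2$ along a free flight is of order $A^{1/3}$ rather than $A$. This gives roughly $V^{2-\gamma}\lesssim A^{1/3}$. On the other hand, $m_2$ solves a heat equation with a drift of size $V$, which gives roughly $A\lesssim V^3$. The two inequalities close when $\gamma<1$. The stochastic convolutions appear as errors in both, and they are small with $\|\widehat Q\|_\infty$. The interplay between high moments and a macroscopic field is in the spirit of the work of Lions and Perthame on the Vlasov--Poisson system \cite{LP}.

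The paper is organized as follows. Section \ref{sec2} collects estimates for the heat semigroup and the collision operator. Section \ref{sec3} treats the stochastic convolutions, and Section \ref{sec4} the local solutions and their continuation. Both theorems are proved in Section \ref{sec5}.

\section{Preparations}\label{sec2}

We use the classical heat kernel bounds on $\T^3$: for $t>0$ and $1\le q\le\infty$,
\begin{equation}\label{heat}
\|\e^{\kappa t\Delta}g\|_\infty\le C\big(1+(\kappa t)^{-3/2}\big)\|g\|_1,\qquad
\|\nabla\e^{\kappa t\Delta}g\|_\infty\le C(\kappa t)^{-\frac12-\frac3{2q}}\|g\|_q .
\end{equation}
Let $P^v_tg=(\e^{\kappa t\Delta}g)(\cdot-tv)$. This is the semigroup generated by $\kappa\Delta_x-v\cdot\nabla_x$. It preserves positivity and is a contraction on every $L^p(\T^3)$.

From now on, $\delta=2-\gamma\in[1,2]$. In this section, constants depend only on $b$ and on the weight exponents. The next lemma is a form of Povzner's inequality due to Bobylev \cite{Bob}; we include the short proof.

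\begin{lemma}\label{povz}
Let $j\ge4$ and $\beta_j=\min\{1,16\pi\|b\|_\infty/(j+2)\}$. For $f\ge0$,
$$\int\<v\>^j\cC^+(f,f)\,\d v\le\beta_j\int\<v\>^jfLf\,\d v+C_j\,m_2[f]\,m_{j-\delta}[f].$$
\end{lemma}

\begin{proof}
Let $E=\<v\>^2+\<v_*\>^2$. Since $|v-v_*||v+v_*|\le E$, there are $\lambda\in[0,1]$ and $\omega\in\S^2$, independent of $\sigma$, such that $\<v'\>^2$ and $\<v'_*\>^2$ equal $E(1\pm\lambda\,\omega\cdot\sigma)/2$. The function $\mu\mapsto(\frac{1+\mu}2)^{j/2}+(\frac{1-\mu}2)^{j/2}$ is even, convex and at most one on $[-1,1]$. Its integral over $\S^2$ with $\mu=\omega\cdot\sigma$ is $16\pi/(j+2)$. Hence
$$\int_{\S^2}b\,\big(\<v'\>^j+\<v'_*\>^j\big)\,\d\sigma\le\beta_jE^{j/2}.$$
By the weak form of $\cC^+$, the left-hand side in the lemma is at most
$$\frac{\beta_j}2\iint f(v)f(v_*)|v-v_*|^\gamma E^{j/2}\,\d v\,\d v_* .$$
Now $E^{j/2}\le\<v\>^j+\<v_*\>^j+C_j(\<v\>^{j-2}\<v_*\>^2+\<v\>^2\<v_*\>^{j-2})$. Moreover, since $j\ge4$,
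$$|v-v_*|^\gamma\<v\>^{j-2}\<v_*\>^2\le2\big(\<v\>^{j-\delta}\<v_*\>^2+\<v\>^2\<v_*\>^{j-\delta}\big),$$
as one checks separately for $|v|\ge|v_*|$ and $|v|<|v_*|$. The result follows.
\end{proof}

We also need pointwise bounds for the gain term. Bounds of this type go back to Carleman \cite{Car}, and the gain of a factor $1/k$ for large polynomial weights is known, see \cite{GMM}. The version below requires no lower bound on $Lf$. Put $k_1=1024\pi\|b\|_\infty$; the normalization of $b$ gives $k_1\ge256$.

\begin{lemma}\label{gain}
Let $k\ge k_1$ and $f\ge0$. At every point $(x,v)$,
\begin{align}
\<v\>^{k+1}\cC^+(f,f)&\le\big(\tfrac12Lf+C_km_2[f]\big)[f]_{k+1},\label{gain1}\\
\<v\>^k\big|2\cC^+(f,h)-fLh\big|&\le\big(\tfrac12Lf+C_k[f]_{k+1}\big)[h]_k .\label{gain2}
\end{align}
\end{lemma}

\begin{proof}
Let $\Pi_p$ be the plane through $v$ orthogonal to $v-p$. Carleman's representation (see \cite{Car,Vil}) states that, for $F\ge0$,
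$$\iint|v-v_*|^\gamma F(v',v'_*)\,\d\sigma\,\d v_*=4\int_{\R^3}\int_{\Pi_p}\frac{|p-p'|^{\gamma-1}}{|v-p|}F(p,p')\,\d p'\,\d p .$$
The left-hand side is unchanged when the arguments of $F$ are exchanged. Also $|p-p'|^{\gamma-1}\le|v-p|^{\gamma-1}$ on $\Pi_p$.

Call $p$ \emph{slow} if $|v|\ge1$ and $|p|\le k^{-1/2}|v|$. Let $D$ be the set of pairs $(p,p')$ such that either $p$ is slow, or neither $p$ nor $p'$ is slow and $|v-p'|\le|v-p|$. For every pair, $(p,p')\in D$ or $(p',p)\in D$. Therefore $|\cC^+(f,h)|\le\cG(f,h)+\cG(h,f)$, where
$$\cG(f,h)=4\|b\|_\infty\int_{\R^3}\int_{\Pi_p}\mathbf 1_D(p,p')|v-p|^{\gamma-2}|f(p)||h(p')|\,\d p'\,\d p .$$

Let $j\in\{k,k+1\}$. If $p$ is slow, the distance $r$ from the origin to $\Pi_p$ satisfies $r^2\ge(1-1/k)|v|^2$, and $\<v\>^2\le8|v-p|^2$. Since $(1-1/k)^{-(k-1)/2}\le2$,
$$\int_{\Pi_p}\<p'\>^{-j}\,\d p'=\frac{2\pi}{j-2}\<r\>^{2-j}\le\frac{64\pi}{k}\<v\>^{-j}|v-p|^2 .$$
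On the rest of $D$, we have $\<p\>,\<p'\>\gtrsim\<v\>$, so $|v-p|^\gamma\lesssim\<p\>^2$. There $p'$ ranges in a disc of area $\pi|v-p|^2$. Adding the two parts and using $k\ge k_1$, we get
\begin{equation}\label{G}
\<v\>^j\cG(f,h)\le\big(\tfrac14L|f|+C_km_2[f]\big)[h]_j
\end{equation}
for arbitrary $f,h$. With $h=f$ and $j=k+1$, this gives \eqref{gain1}.

For \eqref{gain2}, apply \eqref{G} with $j=k$ to $\cG(f,h)$ and with $j=k+1$ to $\cG(h,f)$. Then use $L|h|\le\<v\>m_2[h]\lesssim\<v\>[h]_k$ and $m_2[f]\lesssim[f]_{k+1}$. The same bound on $L|h|$ takes care of $fLh$.
\end{proof}

\section{Maximal estimates for stochastic convolutions}\label{sec3}

Let $\zeta\le T$ be a stopping time and $f$ a predictable process such that, almost surely,
\begin{equation}\label{Kbound}
\sup_{t\le\zeta}\,[\nabla_xf_t]_k\le K .
\end{equation}
For $t\le T$ and $2\le j\le k-4$, define the $L^2(\T^3)$-valued processes
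\begin{align*}
Z_t&=\sum_i\int_0^t\mathbf 1_{s\le\zeta}\,\e^{\kappa(t-s)\Delta}\Big(\int\<v\>^2\sigma_i(v)\cdot\nabla_xf_s(\cdot,v)\,\d v\Big)\d B^i_s,\\
Z^j_t&=\sum_i\int_0^t\mathbf 1_{s\le\zeta}\Big(\int\<v\>^j\sigma_i(v)\cdot P^v_{t-s}\nabla_xf_s(\cdot,v)\,\d v\Big)\d B^i_s .
\end{align*}
The following lemma adapts the estimates of \cite[Section 3]{LXZ}. Averaging in $v$ replaces the negative Sobolev norms used there.

\begin{lemma}\label{conv}
Under \eqref{Kbound}, there is $c=c(k,T)>0$ such that, for all $\lambda>0$,
$$\bP\Big(\sup_{t\le T}\|Z_t\|_2\ge\lambda\Big)+\bP\big(\|Z^j\|_{L^2([0,T]\times\T^3)}\ge\lambda\big)\le4\exp\Big(-\frac{c\lambda^2}{K^2\|\widehat Q\|_\infty}\Big).$$
\end{lemma}

\begin{proof}
We first recall a standard tail bound. Let $S$ be a contraction semigroup on a Hilbert space and $Y_t=\sum_i\int_0^tS(t-s)G_i(s)\,\d B^i_s$, where $\sum_i\|G_i(s)\|^2\le D$ for a constant $D$. Then
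\begin{equation}\label{tail}
\bP\Big(\sup_{t\le T}\|Y_t\|\ge\lambda\Big)\le2\exp\big(-\lambda^2/(32DT)\big).
\end{equation}
This is trivial if $DT>\lambda^2/2$. Otherwise, It\^o's formula gives $\|Y_t\|^2\le DT+2N_t$, where $N=\sum_i\int\<Y,G_i\>\,\d B^i$. If $\|Y\|$ reaches $\lambda$ by time $T$, then at the first such time $N\ge\lambda^2/4$, while the quadratic variation of $N$ is at most $\lambda^2DT$. The exponential martingale inequality yields \eqref{tail}.

Now apply \eqref{cov} at each $x$ and integrate over $\T^3$. For $r\ge0$ and $s\le\zeta$,
$$\sum_i\Big\|\int\<v\>^j\sigma_i(v)\cdot P^v_r\nabla_xf_s\,\d v\Big\|_2^2\le\|\widehat Q\|_\infty\int\<v\>^{2j}\|\nabla_xf_s(\cdot,v)\|_2^2\,\d v\le CK^2\|\widehat Q\|_\infty .$$
With $r=0$ and $j=2$, we can apply \eqref{tail} to $Z$. Next, $Z^j$ is the terminal value of a martingale in $L^2([0,T]\times\T^3)$, whose integrands at time $s\le\zeta$ are the functions
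$$t\mapsto\mathbf 1_{t>s}\int\<v\>^j\sigma_i(v)\cdot P^v_{t-s}\nabla_xf_s\,\d v .$$
So \eqref{tail} applies with $S=I$ and $D=CTK^2\|\widehat Q\|_\infty$.
\end{proof}

\section{Existence and continuation of solutions}\label{sec4}

The next result is pathwise and uses only the continuity of $W$. Its constants depend only on $k$ and $b$.

\begin{proposition}\label{local}
Let $k\ge k_1$ and $f_0\in\cX_k$. Equation \eqref{char} has a unique maximal solution, and for $t<\tau$,
\begin{align}
[f_t]_{k+1}&\le2[f_0]_{k+1}\exp\Big(C\int_0^t\|m_2(s)\|_\infty\,\d s\Big),\label{sup}\\
[\nabla_xf_t]_k&\le2[\nabla_xf_0]_k\exp\Big(C\int_0^t\sup_{r\le s}\,[f_r]_{k+1}\,\d s\Big).\label{lip}
\end{align}
The function $t\mapsto\|m_2(t)\|_\infty$ is continuous on $[0,\tau)$, and it is unbounded if $\tau<\infty$.
\end{proposition}

\begin{proof}
Write $Dh$ for the derivative of $h$ along the curves $t\mapsto(x+\Phi_t(v),v)$. Suppose that on $[0,t]$
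$$Dh+\nu h=F,\qquad \nu\ge0,\qquad \<v\>^j|F|\le\tfrac12\nu H+g(s),$$
where $H$ is a constant and $g\ge0$ depends only on time. Along each curve, $\int_0^t\nu(s)\exp(-\int_s^t\nu)\,\d s\le1$. Hence
\begin{equation}\label{comp}
\sup_{s\le t}\,[h_s]_j\le[h_0]_j+\tfrac12H+\int_0^tg(s)\,\d s .
\end{equation}

\emph{Existence.} Let $f^0=0$, and define $f^{n+1}$ by
$$Df^{n+1}+f^{n+1}Lf^n=\cC^+(f^n,f^n),\qquad f^{n+1}|_{t=0}=f_0 .$$
These functions are nonnegative and continuous. Put $R_0=[f_0]_{k+1}$ and $H_n=\sup_{s\le t}[f^n_s]_{k+1}$. By \eqref{gain1} and \eqref{comp},
$$H_{n+1}\le R_0+\tfrac12H_n+CtH_n^2 .$$
Thus $H_n\le4R_0$ for all $n$ if $tR_0$ is small. The differences $h^n=f^n-f^{n-1}$, $n\ge1$, satisfy
$$Dh^{n+1}+h^{n+1}Lf^n=2\cC^+(f^n,h^n)-f^nLh^n-\cC^+(h^n,h^n).$$
Inequality \eqref{gain1}, applied to $|h^n|$, gives $[\cC^+(h^n,h^n)]_k\lesssim[h^n]_k[h^n]_{k+1}$. Together with \eqref{gain2} and \eqref{comp}, this implies
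$$\sup_{s\le t}\,[h^{n+1}_s]_k\le\big(\tfrac12+CtR_0\big)\sup_{s\le t}\,[h^n_s]_k .$$
So the sequence converges to a solution on an interval of length $c/R_0$. The solution is adapted, since the iterates are.

\emph{Uniqueness and bounds.} Let $f,\tilde f$ be two solutions, possibly with different data. Put $h=f-\tilde f$ and $\bar f=(f+\tilde f)/2$. Then
$$Dh+hL\bar f=2\cC^+(\bar f,h)-\bar fLh .$$
We apply \eqref{gain2} and \eqref{comp} with $H=\sup_{s\le t}[h_s]_k$, and absorb $H/2$. Gronwall's inequality gives
$$[h_t]_k\le2[h_0]_k\exp\Big(C\int_0^t\sup_{r\le s}\,[\bar f_r]_{k+1}\,\d s\Big).$$
This proves uniqueness. Since $\Phi$ does not depend on $x$, the translates $f(\cdot+y)$ are solutions too, and \eqref{lip} follows. Applying \eqref{gain1} and \eqref{comp} to $Df+fLf=\cC^+(f,f)$ gives \eqref{sup} in the same way.

Finally, $m_2$ is continuous in $(t,x)$ by dominated convergence. If it stays bounded on a finite interval $[0,\tau)$, then so does $[f_t]_{k+1}$, and the solution extends beyond $\tau$.
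\end{proof}

\begin{remark}\label{smooth}
Suppose that $[\partial_x^\alpha f_0]_j<\infty$ for all $\alpha$ and $j$. Then the same holds for $f_t$, $t<\tau$. Indeed, $\tau$ does not depend on $k$, by the last assertion of Proposition \ref{local}. Let $\nabla_y$ denote the finite difference of step $y$ in $x$. We claim that $[\nabla_y^nf_t]_j=O(|y|^n)$ for all $n$ and $j$, locally uniformly in $t$. The case $n=1$ is \eqref{lip}. For $n\ge2$, the function $h=\nabla_y^nf$ solves
$$Dh+hLf=2\cC^+(f,h)-fLh+F,$$
where $F$ is a sum of collision terms in $\nabla_y^{n_1}f$ and $\nabla_y^{n_2}f$, with $1\le n_1,n_2\le n$ and $n_1+n_2\ge n$. By induction and \eqref{G}, $[F]_j=O(|y|^n)$ for all $j$. The claim follows from \eqref{gain2} and \eqref{comp}.
\end{remark}

We now pass to the mild formulations.

\begin{lemma}\label{mild}
Let $W$ satisfy Assumption \ref{ass}. Let $\zeta<\tau$ be a stopping time, $\zeta\le T$, up to which $\|f_t\|_{\cX_k}$ is bounded by a constant. Put $J=\int v\<v\>^2f\,\d v$. Almost surely,
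\begin{equation}\label{mild1}
m_2(t)=\e^{\kappa t\Delta}m_2(0)-\int_0^t\e^{\kappa(t-s)\Delta}\div J_s\,\d s-Z_t
\end{equation}
for all $t\le\zeta$. For $2\le j\le k-4$ and almost every $t\le\zeta$,
\begin{equation}\label{mild2}
m_j(t)\le\int\<v\>^jP^v_tf_0\,\d v+\int_0^t\!\!\int\<v\>^jP^v_{t-s}\cC^+(f_s,f_s)\,\d v\,\d s-Z^j_t .
\end{equation}
\end{lemma}

\begin{proof}
Fix $v$ and take the Fourier coefficient of \eqref{char} at $\xi\in2\pi\Z^3$:
$$\widehat f_t(\xi,v)=\e^{-\mathrm i\xi\cdot\Phi_t(v)}\Big(\widehat f_0(\xi,v)+\int_0^t\e^{\mathrm i\xi\cdot\Phi_s(v)}\widehat{\cC(f_s)}(\xi,v)\,\d s\Big).$$
The process $W(\cdot,v)$ is a Brownian motion with covariance $2\kappa tI_3$. So It\^o's formula gives \eqref{ito}, mode by mode. We may integrate in $v$ against $\<v\>^j$ by the stochastic Fubini theorem, since $j\le k-4$ and $\sum_i|\sigma_i(v)|^2=6\kappa$.

Integrating \eqref{ito} against $\<v\>^2$, which is a collision invariant, and then using Duhamel's formula gives \eqref{mild1}. For \eqref{mild2}, first use Duhamel's formula with $P^v$, then integrate against $\<v\>^j$ and drop the loss term.
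\end{proof}

\section{Quantitative estimates}\label{sec5}

We first prove an a priori bound for the energy density, and then deduce the two theorems.

\subsection{Bound on the energy density}

We begin with the choice of $k$. If $\gamma=1$, take $k=k_1$. If $\gamma<1$, then $\delta>1$. Fix $j_0\ge4$ with $\beta_{j_0}\le1/2$, a number $q\in(3,3\delta)$, and an integer $N$ so large that
\begin{equation}\label{beta}
\beta:=1-\frac1q+\frac1{3\delta}+\frac{j_0}{N\delta}<1 .
\end{equation}
Put $j_n=j_0+n\delta$ and $k=\max\{k_1,j_N+4\}$.

Let $\|f_0\|_{\cX_k}\le R$. Then $\|m_j(0)\|_\infty\le C_1R$ for all $j\le k-4$, where $C_1=\int\<v\>^{-5}\,\d v$. For a number $A\ge C_1R+1$, to be chosen later, define
$$\zeta=T\wedge\inf\{t<\tau:\|m_2(t)\|_\infty\ge A\}.$$
By Proposition \ref{local}, $\zeta<\tau$ and
\begin{equation}\label{KA}
\sup_{t\le\zeta}\|m_2(t)\|_\infty\le A,\qquad \sup_{t\le\zeta}\|f_t\|_{\cX_k}\le K,
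\end{equation}
where $K$ is deterministic and depends only on $A,R,T,k,b$. Thus Lemmas \ref{conv} and \ref{mild} apply. Let $\Omega_A$ be the event on which
$$\sup_{t\le\zeta}\|Z_t\|_\infty\le1,\qquad \|Z^{j_n}\|_{L^2([0,T]\times\T^3)}\le A^{-1}\quad(1\le n\le N).$$
If $\gamma=1$, only the first condition is imposed.

\begin{proposition}\label{apriori}
The following bounds hold almost surely on $\Omega_A$.
\begin{itemize}
\item[\rm(1)] If $\gamma<1$, then $\sup_{t\le\zeta}\|m_2(t)\|_\infty\le C_*A^\beta$, with $C_*=C_*(\gamma,b,\kappa,R,T)$.
\item[\rm(2)] If $\gamma=1$, then $\sup_{t\le\zeta}\|m_2(t)\|_\infty\le C_1R+1+C_*\kappa^{-7/8}A^{7/4}$, with $C_*=C_*(b,R,T)$.
\end{itemize}
\end{proposition}

\begin{proof}
Implicit constants depend on $\gamma,b,R,T$ and, only in Step 2 and in the conclusion of (1), on $\kappa$. They never depend on $A$, $K$ or $\|\widehat Q\|_\infty$. For $2\le j\le k-4$, consider the finite random variables
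$$M_j=\sup_{t\le\zeta}\|m_j(t)\|_1,\qquad I_j=\int_0^\zeta\!\!\int m_2\,m_j\,\d x\,\d t,$$
$$G_j=\int_0^\zeta\!\!\iint\<v\>^j\cC^+(f,f)\,\d v\,\d x\,\d t,\qquad \Lambda_j=\int_0^\zeta\!\!\iint\<v\>^jfLf\,\d v\,\d x\,\d t .$$

\emph{Step 1: moment balance.} Integrating \eqref{char} in $x$ and $v$ removes the noise:
\begin{equation}\label{bal}
\|m_j(t)\|_1=\|m_j(0)\|_1+\int_0^t\!\!\iint\<v\>^j\cC(f_s)\,\d v\,\d x\,\d s .
\end{equation}
In particular $M_2=\|m_2(0)\|_1\lesssim1$. Since $\beta_j\le1$, Lemma \ref{povz} gives
\begin{equation}\label{M}
M_j\lesssim1+I_{j-\delta},\qquad j\ge4 .
\end{equation}
By \eqref{KA} and H\"older's inequality between the moments of order $2$ and $j$,
$$I_{j-\delta}\le TAM_{j-\delta}\lesssim AM_j^{1-\delta/(j-2)} .$$
Inserting this into \eqref{M}, and using $\delta\ge1$ and $A\ge1$, we obtain the crude bounds
\begin{equation}\label{crude}
M_j\lesssim A^{j-2},\qquad I_j\le TAM_j\lesssim A^{j-1},\qquad j\ge4 .
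\end{equation}
If $\beta_j\le1/2$, Lemma \ref{povz} also controls the total gain. Indeed, $G_j\le\frac12\Lambda_j+C_jI_{j-\delta}$, while \eqref{bal} at time $\zeta$ gives $\Lambda_j\le\|m_j(0)\|_1+G_j$. Hence
\begin{equation}\label{Gj}
G_j\lesssim1+I_{j-\delta}\qquad\text{if }\beta_j\le1/2 .
\end{equation}

\emph{Step 2: the energy met along a free flight.} In this step $\gamma<1$. Let $g\ge0$ be a function on $\T^3$. By \eqref{heat}, \eqref{KA} and $M_2\lesssim1$, for $s<t\le\zeta$ and any $v$,
$$\int m_2(t)\,P^v_{t-s}g\,\d x\le\|\e^{\kappa(t-s)\Delta}m_2(t)\|_\infty\|g\|_1\lesssim\min\{A,\,1+(t-s)^{-3/2}\}\,\|g\|_1 .$$
Splitting the time integral at $t-s=A^{-2/3}$ gives
\begin{equation}\label{flight}
\int_s^\zeta\!\!\int m_2(t)\,P^v_{t-s}g\,\d x\,\d t\lesssim A^{1/3}\|g\|_1 ,
\end{equation}
uniformly in $s$ and $v$. This bound is pathwise.

Let $j=j_n$ with $1\le n\le N$. Multiply \eqref{mild2} by $m_2(t)\ge0$ and integrate over $[0,\zeta]\times\T^3$. Apply \eqref{flight} with $g=f_0(\cdot,v)$ and with $g=\cC^+(f_s,f_s)(\cdot,v)$. We get
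$$I_j\lesssim A^{1/3}\big(\|m_j(0)\|_1+G_j\big)+A\|Z^j\|_{L^1([0,T]\times\T^3)} .$$
On $\Omega_A$ the last term is at most $\sqrt T$. Hence, by \eqref{Gj},
$$I_{j_n}\lesssim A^{1/3}\big(1+I_{j_{n-1}}\big),\qquad1\le n\le N .$$
We start this recursion from the bound $I_{j_0}\lesssim A^{j_0}$ given by \eqref{crude}. Then $I_{j_n}\lesssim A^{j_0+n/3}$, and \eqref{M} yields
\begin{equation}\label{good}
M_{j_N}\lesssim A^{j_0+N/3}.
\end{equation}

\emph{Step 3: conclusion.} Let $q>3$ and let $\theta=1/(j-2)$ satisfy $\theta q\le1$. Since $|J|\le m_3\le m_2^{1-\theta}m_j^\theta$, for $t\le\zeta$,
$$\|J_t\|_q^q\le A^{q-1}\int m_2^{1-\theta q}m_j^{\theta q}\,\d x\le A^{q-1}M_2^{1-\theta q}M_j^{\theta q}.$$
The singularity $t^{-1/2-3/(2q)}$ in \eqref{heat} is integrable because $q>3$. So \eqref{mild1} gives, on $\Omega_A$,
\begin{equation}\label{last}
\sup_{t\le\zeta}\|m_2(t)\|_\infty\le C_1R+1+C\kappa^{-\frac12-\frac3{2q}}A^{1-1/q}M_j^\theta ,
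\end{equation}
where $C$ does not depend on $\kappa$.

If $\gamma<1$, take $j=j_N$ and the exponent $q$ of \eqref{beta}. Then $\theta\le1/(N\delta)<1/q$, and \eqref{good} shows that
$$A^{1-1/q}M_j^\theta\lesssim A^{1-1/q+(j_0+N/3)/(N\delta)}=A^\beta .$$
This proves (1). If $\gamma=1$, take $q=4$ and $j=6$. By \eqref{crude}, $M_6^{1/4}\lesssim A$, and \eqref{last} gives (2).
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{global}}

\begin{proof}[Proof of Theorem \ref{main}]
If $\gamma<1$, choose $A\ge C_1R+1$ so large that $C_*A^\beta<A$. This is possible because $\beta<1$ and $C_*$ does not depend on $A$. If $\gamma=1$, take $A=C_1R+3$ and choose $\kappa_0$ such that $C_*\kappa_0^{-7/8}A^{7/4}\le1$.

In both cases, Proposition \ref{apriori} gives $\sup_{t\le\zeta}\|m_2(t)\|_\infty<A$ on $\Omega_A$. By continuity, $\zeta=T$ on this event. Hence $\tau>T$ there, and \eqref{KA} gives the bound in $\cX_k$.

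It remains to estimate $\bP(\Omega_A^c)$. By \eqref{KA}, the functions $m_2(t)$ and $J_t$ have Lipschitz constants at most $CK$ for $t\le\zeta$. Using \eqref{mild1}, and \eqref{heat} with $q=\infty$, we obtain the deterministic bound
$$\sup_{t\le\zeta}\|\nabla Z_t\|_\infty\le CK\big(1+\sqrt{T/\kappa}\big).$$
On $\T^3$ one has $\|g\|_\infty\le C(\|g\|_2^{2/5}\|\nabla g\|_\infty^{3/5}+\|g\|_2)$. So there is $\lambda\in(0,A^{-1}]$, depending only on $A,K,T,\kappa$, such that $\sup_{t\le T}\|Z_t\|_2<\lambda$ implies $\sup_{t\le\zeta}\|Z_t\|_\infty\le1$. Applying Lemma \ref{conv} to $Z$ and to the finitely many $Z^{j_n}$, we conclude that
$$\bP(\Omega_A^c)\le C\exp\Big(-\frac{c\lambda^2}{K^2\|\widehat Q\|_\infty}\Big).$$
Neither $\lambda$ nor $K$ depends on $Q$ except through $\kappa$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Let $A(\kappa,R)$ and $K(\kappa,R)$ be the constants just constructed for $T=1$. By Example \ref{ex}, for given $\kappa$ and $R$ the exceptional probability in Theorem \ref{main} tends to zero with $\ell$. Conditionally on the past at time $t_n$, the datum $f_{t_n}$ is fixed and the new noise is a $Q_{\kappa_n,\ell_n}$-Wiener process. So the theorem applies conditionally at each stage.

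(1) Put $R_0=R$ and $R_{n+1}=K(\kappa_n,R_n)$. Choose $\ell_n$ such that the exceptional probability for $(\kappa_n,R_n)$ is at most $\varepsilon2^{-n-1}$. Given that $\tau>n$ and $\|f_n\|_{\cX_k}\le R_n$, the same holds at time $n+1$ except with that probability. Summing over $n$ gives the result.

(2) Suppose that $t_n<\tau$ is defined. Let $R_n$ be the least positive integer not smaller than $\|f_{t_n}\|_{\cX_k}$. Choose $\ell_n$ such that the exceptional probability for $(\kappa_n,R_n)$ is at most $1/2$. Run the equation with these parameters and set
$$t_{n+1}=(t_n+1)\wedge\inf\{t\ge t_n:\|m_2(t)\|_\infty\ge A(\kappa_n,R_n)\}.$$
By Proposition \ref{local}, the solution exists up to and including $t_{n+1}$, and $f_{t_{n+1}}\in\cX_k$. Thus the construction never stops. Conditionally on the past at time $t_n$, the event $\{t_{n+1}=t_n+1\}$ has probability at least $1/2$. By L\'evy's conditional Borel--Cantelli lemma, infinitely many of these events occur almost surely. Hence $t_n\to\infty$ and $\tau=\infty$.

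In both cases, each component of $W(\cdot,v)$ has total quadratic variation $\sum_n2\kappa_n(t_{n+1}-t_n)\le2\varepsilon$.
\end{proof}

\end{document}
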